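\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X_\psi}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\LL}{\Lambda^{(2)}}
\newcommand{\sv}{\mathsf v}
\newcommand{\ii}{\mathsf i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
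\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\PSL}{PSL}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Effective joint equidistribution of cylinders and holonomies]{Effective Joint Equidistribution of Cylinders and Holonomies for Relatively Anosov Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected semisimple real algebraic group without compact factors and let $\Gamma<G$ be a torsion-free Zariski dense subgroup which is relatively Anosov with respect to some parabolic subgroup. We prove that flat cylinders and their holonomies equidistribute jointly with a power saving error term. This strengthens a theorem of Chow--Fromm, and the error term is new already for Borel Anosov subgroups. We extend the result to transverse subgroups with a gap at infinity, and without error term to all transverse subgroups with finite Bowen--Margulis--Sullivan measure. We also count Jordan projections and holonomies in exponentially small windows.
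\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and setup}

Let $G$ be a connected semisimple real algebraic group with Cartan subspace $\fa$, simple roots $\Pi$ and opposition involution $\ii$. Fix a nonempty $\ii$-invariant subset $\Theta\subset\Pi$. Let $P=LN$ and $P^+=LN^+$ be the corresponding opposite parabolic subgroups, where $\fn=\log N$ is a sum of positive root spaces and $\fn^+=\log N^+$ is a sum of negative ones. Put $\F=G/P$, and let $\F^{(2)}=G\cdot(e^+,e^-)\cong G/L$ be the set of pairs in general position. Let $\fa_\Theta=\bigcap_{\alpha\notin\Theta}\ker\alpha$. The quotient of $L$ by the subgroup generated by its root subgroups is a product
\[H=A_\Theta\times M_\Theta,\qquad A_\Theta=\exp\fa_\Theta,\quad M_\Theta\text{ compact}.\]
We write $\pr:L\to H$ for the quotient map and for its differential. When $\Theta=\Pi$, the group $H$ is the usual $AM$. Let $\mu$ be the Cartan projection. Let $\mu_\Theta:G\to\fa_\Theta$ and $\sigma:G\times\F\to\fa_\Theta$ be the orthogonal projections of $\mu$ and of the Iwasawa cocycle.

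Throughout the paper, $\Gamma<G$ is a torsion-free Zariski dense \emph{transverse} subgroup. This means that $\Gamma$ is discrete, that $\alpha(\mu(\gamma))\to\infty$ as $\gamma\to\infty$ in $\Gamma$ for each $\alpha\in\Theta$, and that distinct points of the limit set $\Lambda\subset\F$ are in general position. Then $\Gamma$ acts on $\Lambda$ as a minimal convergence group. It is \emph{Anosov} if this action is uniform and \emph{relatively Anosov} if it is geometrically finite \cite{KLP,CZZb}. In particular, Anosov subgroups are relatively Anosov.

An element $\gamma\in\Gamma$ is \emph{loxodromic} if $\gamma=glg^{-1}$, where $l\in L$ and $\Ad(l)$ has spectral radius less than $1$ on $\fn^+$. Its fixed points are $\gamma^\pm=ge^\pm$. Writing $\pr(l)=(\exp\lambda(\gamma),m)$ defines the \emph{Jordan projection} $\lambda(\gamma)\in\fa_\Theta$ and the \emph{holonomy} $h_\gamma$, which is the conjugacy class of $m$. All holonomies together generate a closed normal subgroup $M_\Gamma<M_\Theta$, with Haar probability measure $m_\Gamma$.

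Let $\LL$ be the set of pairs of distinct points of $\Lambda$. The action $\gamma(x,y,w)=(\gamma x,\gamma y,w+\sigma(\gamma,x))$ on $\LL\times\fa_\Theta$ is proper, and we put $\Omega=\Gamma\backslash(\LL\times\fa_\Theta)$. The conjugacy class of a primitive loxodromic element $\gamma$ determines a \emph{flat cylinder}
\[C=\Gamma(\{(\gamma^+,\gamma^-)\}\times\fa_\Theta)\cong\fa_\Theta/\mathbb Z\lambda(\gamma).\]
We give $C$ its Lebesgue measure $V_C$ and write $\lambda(C)=\lambda(\gamma)$, $h_C=h_\gamma$. For $\Theta=\Pi$, the space $\Omega$ is a subset of $\Gamma\backslash G/M$, and these are the positively oriented maximal flat cylinders of \cite{CF}.

Fix $\psi\in\fa_\Theta^*$ and put
\[|\gamma|=\psi(\mu_\Theta(\gamma)),\qquad \ell(\gamma)=\psi(\lambda(\gamma)),\qquad \ell(C)=\psi(\lambda(C)).\]
For $E\subset\Gamma$, let $\delta_\psi(E)$ be the abscissa of convergence of $a\mapsto\sum_{\gamma\in E}e^{-a|\gamma|}$. We always normalize
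\[\delta_\psi(\Gamma)=1.\]
For Borel Anosov subgroups, this says that $\psi$ is a tangent form. We call $\psi$ \emph{positive} if it is positive on the nonzero vectors of the asymptotic cone of $\mu_\Theta(\Gamma)$. Positivity is automatic for relatively Anosov subgroups \cite[Theorem 1.3]{CZZb}.

Suppose that $\sum_\Gamma e^{-|\gamma|}=\infty$. Then there are unique conformal probability measures $\nu_\psi$ and $\nu_{\psi\circ\ii}$ on $\Lambda$. Their product, multiplied by the usual continuous density, is a $\Gamma$-invariant Radon measure $m^{(2)}$ on $\LL$. Multiplying by Lebesgue measure gives the Bowen--Margulis--Sullivan (BMS) measures $\mathsf m_\psi$ on $\Omega$ and $m_{\X}$ on $\X=\Gamma\backslash(\LL\times\R)$, where $\Gamma$ acts on $\R$ through $\psi\circ\sigma$. The translation flow on $(\X,m_{\X})$ is conservative and ergodic \cite{CZZa,BCZZa}. For relatively Anosov subgroups the series does diverge and $|m_{\X}|<\infty$ \cite{CZZb,BCZZb}.

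\subsection{Statement of the main results}

For $f\in C_c(\Omega)$ and a class function $\varphi$ on $M_\Theta$, put
\[\mu_T(f\otimes\varphi)=\sum_{\ell(C)\le T}V_C(f)\varphi(h_C),\qquad
\hat\mu_T(f\otimes\varphi)=\sum_{\ell(C)\le T}\frac{V_C(f)}{\ell(C)}\varphi(h_C),\]
\[\mu_\infty(f\otimes\varphi)=\frac{\mathsf m_\psi(f)}{|m_{\X}|}\int_{M_\Gamma}\varphi\,dm_\Gamma .\]
Chow--Fromm \cite{CF} proved that $e^{-T}\mu_T$ and $Te^{-T}\hat\mu_T$ converge to $\mu_\infty$ when $\Gamma$ is Anosov and $\Theta=\Pi$. Our main theorem gives a power saving, allows any $\Theta$, and allows parabolic elements.

If $f$ is supported in a compact set $\mathcal K\subset\Omega$, then $\|f\|_{\Lip}$ denotes the Lipschitz norm of its lift on a fixed compact subset of $\LL\times\fa_\Theta$ whose interior projects onto a set containing $\mathcal K$. Here $\F$ carries a Riemannian metric. We write $\Li(x)=\int_2^x du/\log u$.

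\begin{theorem}[Effective joint equidistribution]\label{thm:main}
Suppose that $G$ has no compact factors and $\Gamma$ is relatively Anosov. There is $\eta>0$ with the following property. For every compact $\mathcal K\subset\Omega$, every Lipschitz function $f$ supported in $\mathcal K$, every Lipschitz class function $\varphi$ on $M_\Theta$ and every $T\ge1$,
\begin{align*}
\mu_T(f\otimes\varphi)&=e^T\mu_\infty(f\otimes\varphi)+O_{\mathcal K}\big(\|f\|_{\Lip}\|\varphi\|_{\Lip}\,e^{(1-\eta)T}\big),\\
\hat\mu_T(f\otimes\varphi)&=\Li(e^T)\mu_\infty(f\otimes\varphi)+O_{\mathcal K}\big(\|f\|_{\Lip}\|\varphi\|_{\Lip}\,e^{(1-\eta)T}\big).
\end{align*}
\end{theorem}

Since $\X$ need not be compact, the next statement requires an additional argument.

\begin{theorem}[Effective equidistribution of holonomies]\label{thm:hol}
In the setting of Theorem \ref{thm:main}, there is $\eta>0$ such that
\[\sum_{\ell(C)\le T}\varphi(h_C)=\Li(e^T)\int_{M_\Gamma}\varphi\,dm_\Gamma+O\big(\|\varphi\|_{\Lip}\,e^{(1-\eta)T}\big).\]
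\end{theorem}

\begin{remark}\label{rem:compact}
If $G$ has compact factors, we prove both theorems for each finite linear combination $\varphi$ of irreducible characters, with $\eta$ and the implied constants depending on $\varphi$. We do not prove uniformity in $\varphi$ in that case. It is related to the spectral gap problem for dense subgroups of compact Lie groups.
\end{remark}

\subsection{Joint equidistribution for transverse subgroups}

Geometric finiteness enters Theorem \ref{thm:main} mainly through a \emph{gap at infinity}: the elements of $\Gamma$ which describe excursions out of some compact set have critical exponent less than $1$. Definition \ref{def:gap} makes this precise. It is our formulation of the strong positive recurrence condition of Schapira--Tapie \cite{ST} and Wen \cite{Wen}.

\begin{theorem}\label{thm:transverse}
Let $\Gamma$ be transverse.
\begin{enumerate}
\item Suppose that $\sum_\Gamma e^{-|\gamma|}=\infty$ and $|m_{\X}|<\infty$. Then, for any $G$, any $f\in C_c(\Omega)$ and any continuous class function $\varphi$, both $e^{-T}\mu_T(f\otimes\varphi)$ and $Te^{-T}\hat\mu_T(f\otimes\varphi)$ tend to $\mu_\infty(f\otimes\varphi)$.
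\item Suppose that $\Gamma$ has a gap at infinity. Then the hypotheses of \textup{(1)} hold. If moreover $\psi$ is positive and $G$ has no compact factors, then the estimates of Theorem \ref{thm:main} hold with $\eta$ depending on $\mathcal K$.
\end{enumerate}
\end{theorem}

Part (1) contains the joint equidistribution theorem of \cite{CF}. We do not know whether the hypotheses of part (2) are necessary for a power saving.

\subsection{Joint equidistribution in shrinking windows}

Our estimates are uniform over the whole unitary dual of $H$, so we can also localize the vector $\lambda(C)$. Let $\Gamma$ be relatively Anosov. The set of forms with critical exponent $1$ is an analytic hypersurface near $\psi$ (see Section \ref{sec:windows}). Let $\sv\in\fa_\Theta$ be the vector which annihilates its tangent space at $\psi$ and satisfies $\psi(\sv)=1$.

\begin{theorem}\label{thm:window}
In the setting of Theorem \ref{thm:main}, there are $c,\eta>0$ with the following property. For every $T\ge1$ and every ball $B$ of radius at least $e^{-\eta T}$ contained in the unit ball of $\fa_\Theta$,
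\begin{multline*}
\sum_{\lambda(C)\in T\sv+B}\varphi(h_C)=\frac{c\,e^T}{T^{(\#\Theta+1)/2}}\int_Be^{\psi(w)}dw\\
\cdot\Big(\big(1+O(T^{-1/2})\big)\int_{M_\Gamma}\varphi\,dm_\Gamma+O\big(\|\varphi\|_{\Lip}\,e^{-\eta T}\big)\Big).
\end{multline*}
\end{theorem}

\subsection{Comparison with the rank one case}

In rank one, joint equidistribution is due to Margulis--Mohammadi--Oh \cite{MMO}, who also showed how exponential mixing of the frame flow yields an error term. Such mixing was proved by Sarkar--Winter \cite{SW} and Chow--Sarkar \cite{CS22} for convex cocompact groups, and by Li--Pan--Sarkar \cite{LPS} for geometrically finite real hyperbolic manifolds. Theorems \ref{thm:main} and \ref{thm:hol} cover torsion-free Zariski dense geometrically finite subgroups of every simple rank one group. For closed manifolds of variable negative curvature, see the recent work of Wu \cite{Wu}.

\subsection{Related results in higher rank}

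For Anosov subgroups and $\varphi=1$, Theorem \ref{thm:hol} is due to Chow--Sarkar \cite{CS24}, and to Delarue--Monclair--Sanders \cite{DMS} in the projective case. These works treat neither holonomies nor cusps. Blayac--Canary--Zhu--Zimmer \cite{BCZZb} proved the case $\varphi=1$ of Theorem \ref{thm:transverse}(1), and the case $\varphi=1$ of Theorem \ref{thm:hol} without error term. We use their results to identify our main terms.

Chow--Oh \cite{CO} counted Jordan projections and holonomies of Borel Anosov subgroups in tubes of fixed size. Guedes Bonthonneau--Lefeuvre--Weich \cite{GLW} obtained asymptotic expansions of correlations under a Diophantine hypothesis. Kim--Oh--Pan \cite{KOP} built a countable coding and proved quantitative local mixing on $\Gamma\backslash G/M$ for relatively Borel Anosov representations of Fuchsian groups satisfying a root-balance condition. Like us, they work at scales adapted to the simple roots. To our knowledge, no power saving was known in higher rank for holonomies, or for general relatively Anosov subgroups even when $\varphi=1$.

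\subsection{Example: Self-joinings of geometrically finite groups}

Let $\Delta<\PSL_2\C$ be torsion-free and geometrically finite, with critical exponent $\delta$. Let $\rho$ be a type-preserving isomorphism of $\Delta$ onto another such group. Suppose that $\{(\gamma,\rho(\gamma)):\gamma\in\Delta\}$ is Zariski dense in the real algebraic group $\PSL_2\C\times\PSL_2\C$. This subgroup is relatively Anosov, and $M_\Gamma=\mathbb S^1\times\mathbb S^1$ by \cite{GR}. Approximating indicator functions in Theorem \ref{thm:hol} gives the following.

\begin{corollary}
There is $\eta>0$ such that, for all arcs $I,J\subset\mathbb S^1$, the number of primitive loxodromic classes $[\gamma]$ in $\Delta$ of translation length at most $T$ with $h_\gamma\in I$ and $h_{\rho(\gamma)}\in J$ is
\[\frac{|I||J|}{(2\pi)^2}\Li(e^{\delta T})+O(e^{(\delta-\eta)T}).\]
\end{corollary}

\subsection{Outline of the proof of Theorem \ref{thm:main}}

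Unlike \cite{CF}, we do not use mixing. Around every point of $\LL$ we construct a small rectangle whose returns under $\Gamma$ form a free semigroup. The construction is a two-sided version of the nice sets of Rivera-Letelier \cite{RL}. It gives a full shift on a countable alphabet, and the gap at infinity gives exponential tails.

We then apply Dolgopyat's method \cite{Dol98,Dol02,SW} to transfer operators twisted by a unitary representation $\pi$ of $H$. The difficulty is that $\Gamma$ contracts the simple root directions at unrelated rates $\kappa_\alpha$. We attach to each $\alpha\in\Theta$ an ideal $\fh_\alpha$ of the Lie algebra of $H$, and measure a word $\gamma$ by
\[\omega_\pi(\gamma)=\max_{\alpha\in\Theta}\|d\pi|_{\fh_\alpha}\|\,\kappa_\alpha(\gamma).\]
This one quantity bounds the oscillation of the twisted cocycle from above and its non-integrability from below. Long letters can jump over the scale at which cancellation occurs. We control them by using majorants that grow only like a small power of the distance. Cancellation then follows from a variance identity, and we need no doubling property of the measure.

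\subsection*{Organization}
Section \ref{sec:visits} defines the gap at infinity and verifies it for relatively Anosov subgroups. Section \ref{sec:coding} constructs the coding. Section \ref{sec:NI} proves non-integrability, and Section \ref{sec:transfer} proves the spectral bounds. Theorems \ref{thm:main}, \ref{thm:hol} and \ref{thm:transverse} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:window} in Section \ref{sec:windows}.

\section{Visits and the gap at infinity}\label{sec:visits}

The letter $F$ denotes finite subsets of $\Gamma$. Since $\delta_\psi(\Gamma)<\infty$, we have $|\gamma|\to+\infty$ as $\gamma\to\infty$. Multiplying $\gamma$ on either side by elements of a compact set changes $\mu_\Theta(\gamma)$ by $O(1)$, so $\delta_\psi(FEF)=\delta_\psi(E)$.

We use the following standard convergence property \cite{KLP,CZZa,Qui}. Every sequence of distinct elements of $\Gamma$ has a subsequence for which there are $\xi^\pm\in\Lambda$ such that
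\begin{equation}\label{eq:conv}
\gamma_n^{\pm1}x\to\xi^\pm\quad\text{and}\quad\sigma(\gamma_n^{\pm1},x)=\mu_\Theta(\gamma_n^{\pm1})+O(1),
\end{equation}
uniformly on compact sets of points $x\in\F$ in general position with $\xi^\mp$. We then write $\gamma_n\leadsto(\xi^+,\xi^-)$.

\subsection{Visits}

For $z=(x,y)\in\F^{(2)}$ and $g\in\Gamma$, put $t_z(g)=\psi(\sigma(g,g^{-1}x))$. Then $t_z(gg')=t_z(g)+t_{g^{-1}z}(g')$. If $z\in gO$, we call $g$ a \emph{visit} of $z$ to $O$ at time $t_z(g)$.

\begin{lemma}\label{lem:conv}
Let $\gamma_n\in\Gamma$ be distinct. Suppose that $z_n\to(x,y)$ and $\gamma_n^{-1}z_n\to(x',y')$ in $\F^{(2)}$, with both limits in $\LL$. If $t_{z_n}(\gamma_n)$ is bounded below, then $\gamma_n\leadsto(x,y')$ and $t_{z_n}(\gamma_n)=|\gamma_n|+O(1)$.
\end{lemma}

\begin{proof}
Consider a subsequence with $\gamma_n\leadsto(\xi^+,\xi^-)$. If $x'=\xi^-$, then $y'\ne\xi^-$, so $y=\xi^+$ and $x\ne\xi^+$. This gives $t_{z_n}(\gamma_n)=-|\gamma_n^{-1}|+O(1)$, which is excluded. Hence $x'\neq\xi^-$. By \eqref{eq:conv} we get $x=\xi^+$ and the estimate. Finally $y\ne\xi^+$ gives $y'=\xi^-$.
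\end{proof}

Consequently, for relatively compact $Q\subset\LL$,
\begin{equation}\label{eq:time}
z\in Q\cap\gamma Q,\quad t_z(\gamma)\ge0\quad\Longrightarrow\quad\big|t_z(\gamma)-|\gamma|\big|\le C_Q .
\end{equation}
In particular, $z\in Q$ has finitely many visits to $Q$ in any bounded subinterval of $[0,\infty)$.

\begin{definition}\label{def:gap}
For $Q,O\subset\LL$ and $t_0\ge0$, let $\Gamma(Q,O,t_0)$ be the set of $\gamma\in\Gamma$ admitting a \emph{witness}: a point $z\in Q\cap\gamma Q$ with $t_z(\gamma)\ge0$ which has no visit to $O$ at a time in the interval $(t_0,t_z(\gamma)-t_0)$. Put $\Gamma(Q,O)=\Gamma(Q,O,0)$. We say that $\Gamma$ has a \emph{gap at infinity} if $\delta_\psi(\Gamma(Q,Q))<1$ for some compact $Q\subset\LL$ with nonempty interior.
\end{definition}

For relatively compact $Q$ and any $t_0$, there is $F$ with
\begin{equation}\label{eq:margin}
\Gamma(Q,Q,t_0)\subset F\,\Gamma(Q,Q)\,F.
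\end{equation}
Indeed, if $t_z(\gamma)>2t_0$, cut $\gamma$ at the last visit of time at most $t_0$ and at the first visit of time at least $t_z(\gamma)-t_0$. By \eqref{eq:time}, the two outer pieces lie in a finite set, as do the elements with $t_z(\gamma)\le 2t_0$.

\begin{lemma}[Connecting lemma]\label{lem:connect}
Let $Q,O',O,V\subset\LL$, where $Q$ and $O'$ are compact, $O\supset O'$ is open, and $V$ is open and nonempty. There are $F$ and $t_0$ such that
\[\Gamma\subset F\,\Gamma(V,\emptyset)\,F\qquad\text{and}\qquad\Gamma(Q,O)\subset F\,\Gamma(V,O',t_0)\,F.\]
\end{lemma}

\begin{proof}
By a diagonal argument, it suffices to show that every sequence of distinct elements $\gamma_n$ of the left-hand side has a subsequence in the right-hand side for some $F$ and $t_0$. Assume that $\gamma_n\leadsto(\xi^+,\xi^-)$. Choose a nonempty open product $V^+\times V^-\subset V$ and a point $(p,q)$ in it. By minimality there are $f_1,f_2\in\Gamma$ with $f_1\xi^+\in V^+$ and $f_2^{-1}\xi^-\in V^-$. Then $f_2p\ne\xi^-$ and $f_1^{-1}q\ne\xi^+$. So for large $n$, the point $\tilde z_n=(f_1\gamma_nf_2p,q)$ is a witness for $f_1\gamma_nf_2\in\Gamma(V,\emptyset)$. This proves the first inclusion.

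Now let $\gamma_n\in\Gamma(Q,O)$ have witnesses $z_n=(x_n,y_n)$. By Lemma \ref{lem:conv}, we may assume that $z_n\to(\xi^+,y)$ and $\gamma_n^{-1}z_n\to(x',\xi^-)$ in $Q$. Suppose that there is no $t_0$ for which $\tilde z_n$ is a witness for $f_1\gamma_nf_2\in\Gamma(V,O',t_0)$ for all large $n$. Put $z_n^*=f_1^{-1}\tilde z_n$. Along a subsequence there are then $g_n\in\Gamma$ with
\[g_n^{-1}z_n^*\to(a,b)\in O',\qquad t_{z_n^*}(g_n)\to\infty,\qquad t_{z_n^*}(\gamma_n)-t_{z_n^*}(g_n)\to\infty.\]
We have $z_n^*\to(\xi^+,f_1^{-1}q)$ and $\gamma_n^{-1}z_n^*\to(f_2p,\xi^-)$. Lemma \ref{lem:conv} therefore gives $g_n\leadsto(\xi^+,b)$ and $g_n^{-1}\gamma_n\leadsto(a,\xi^-)$. Since $y\ne\xi^+$ and $x'\ne\xi^-$, it follows that $g_n^{-1}y_n\to b$ and $g_n^{-1}x_n=(g_n^{-1}\gamma_n)\gamma_n^{-1}x_n\to a$. Thus $g_n$ is eventually a visit of $z_n$ to $O$. By \eqref{eq:conv},
\[t_{z_n}(g_n)=|g_n|+O(1),\qquad t_{z_n}(\gamma_n)-t_{z_n}(g_n)=|g_n^{-1}\gamma_n|+O(1).\]
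Both tend to infinity, which contradicts the choice of $z_n$.
\end{proof}

\subsection{Relatively Anosov subgroups}

\begin{proposition}\label{prop:relgap}
If $\Gamma$ is relatively Anosov, then it has a gap at infinity, and $\Gamma Q=\LL$ for some compact $Q$.
\end{proposition}

\begin{proof}
By \cite{Bow,Yam}, $\Gamma$ acts properly on a proper geodesic hyperbolic space with boundary $\Lambda$. Moreover, there is an invariant locally finite family of disjoint open horoballs whose complement lies in $\Gamma\overline B(o,r_0)$, for some point $o$ and some $r_0$. Let $Q$ be the compact set of pairs joined by a geodesic meeting $\overline B(o,r_0)$. No geodesic line stays in one horoball, so $\Gamma Q=\LL$. By Baire's theorem, $Q$ has nonempty interior.

Let $c$ be a geodesic from $y$ to $x$, with $c(0)$ at bounded distance from $o$ and $c(u)$ at bounded distance from $go$. Then $t_{(x,y)}(g)\to\pm\infty$ uniformly as $u\to\pm\infty$. To see this for $u_n\to+\infty$, pass to a subsequence with $(x_n,y_n)\to(x,y)$ and $g_n^{-1}(x_n,y_n)\to(x',y')$. Then $g_no\to x$ and $g_n^{-1}o\to y'\neq x'$, and \eqref{eq:conv} applies. The other case follows by inverting $g$.

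Let $\gamma\in\Gamma(Q,Q)$, and let $c$ join the two points of a witness, with $c(0)$ near $o$ and $c(u)$ near $\gamma o$. By the previous paragraph, there is a constant $C$ such that $u\ge-C$ and $c([C,u-C])$ misses $\Gamma\overline B(o,r_0)$. Except for finitely many $\gamma$, this segment is nonempty. It then lies in a single horoball, which is at bounded distance from both $o$ and $\gamma o$. Hence $\Gamma(Q,Q)$ is covered by a finite set and finitely many cosets of maximal parabolic subgroups. These subgroups have critical exponent less than $1$ by \cite[Corollary 7.2]{CZZb}.
\end{proof}

\section{Nice rectangles and free semigroups}\label{sec:coding}

Fix $z_0\in\LL$. After conjugating $\Gamma$, we assume that $z_0=(e^+,e^-)$. We keep the original $\sigma$ and $|\cdot|$. They differ from those of the conjugate group by a smooth coboundary and by $O(1)$, which does not affect the arguments below.

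\subsection{Returns to a small rectangle}

We use the charts $X\mapsto\exp(X)e^+$ on $\fn^+$ and $Y\mapsto\exp(-Y)e^-$ on $\fn$. When $x$ and $\gamma x$ both lie in the first chart, define $l(\gamma,x)\in L$ by $\gamma\exp(x)\in\exp(\gamma x)\,l(\gamma,x)N$. This is a cocycle, and so is
\[c(\gamma,x)=\pr(l(\gamma,x))\in H.\]
Let $b(\gamma,x)\in\fa_\Theta$ be the logarithm of the $A_\Theta$-component of $c(\gamma,x)$, and put $\tau=\psi\circ b$. The cocycles $b$ and $\sigma$ differ by a smooth coboundary. For $\gamma\in N^+LN$ we write $\gamma=n_\gamma^+l_\gamma n_\gamma$. Then $l(\gamma,x)=l_\gamma\,l(n_\gamma,x)$.

Since $\Gamma$ is a torsion-free convergence group, $\Gamma\cap L$ is trivial or is generated by a loxodromic element $\gamma_0$ with $\gamma_0^+=e^+$. In the second case, choose Euclidean norms for which $\Ad(\gamma_0)|_{\fn^+}$ and $\Ad(\gamma_0^{-1})|_{\fn}$ have norm less than $1$. Let $B_\eps^+\subset\fn^+$ and $B^-_\eps\subset\fn$ be the open balls of radius $\eps$ about the origin. We call $\gamma$ a \emph{return} of a set $R$ if $\gamma R\cap R\ne\emptyset$.

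\begin{lemma}\label{lem:forward}
There are $\theta\in[\frac14,1)$ and $c_*>0$ such that the following holds for all small $\eps$. If $\gamma\ne e$ is a return of $B^+_\eps\times B_\eps^-$, then exactly one of $\gamma,\gamma^{-1}$ is \emph{forward}. Here a return $\gamma$ is called forward if:
\begin{enumerate}
\item $\gamma\in N^+LN$, and $\log n_\gamma^+$ and $\log n_\gamma$ have norm at most $2\eps$;
\item either $\gamma=\gamma_0^k$ with $k\ge1$, or $\gamma|_{B_\eps^+}$ and $\gamma^{-1}|_{B_\eps^-}$ are $\frac14$-Lipschitz;
\item for $x\in B_\eps^+$ we have $\|\Ad(l(\gamma,x))|_{\fn^+}\|\le\theta$, $\tau(\gamma,x)\ge c_*$ and $\psi(\sigma(\gamma,x))\ge c_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (3), $\gamma$ and $\gamma^{-1}$ are not both forward. For $\gamma_0^k$ the assertions hold because $\ell(\gamma_0)>0$ and $\sigma(\gamma_0^k,x)=k\lambda(\gamma_0)+O(\eps)$.

Let $\gamma_n\notin L$ be returns for radii $\eps_n\to0$. They leave every finite set. By Lemma \ref{lem:conv}, after passing to a subsequence and possibly inverting, $\gamma_n\leadsto(e^+,e^-)$. Thus $\gamma_n\in N^+LN$ with $n^+_{\gamma_n},n_{\gamma_n}\to e$. Applying \eqref{eq:conv} to $l_{\gamma_n}=(n^+_{\gamma_n})^{-1}\gamma_nn_{\gamma_n}^{-1}$, we get
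\[\Ad(l_{\gamma_n})|_{\fn^+}\to0,\qquad\Ad(l_{\gamma_n}^{-1})|_{\fn}\to0.\]
Together with \eqref{eq:conv}, this gives (2) and (3) for large $n$. The bound in (1) follows from (2).
\end{proof}

\subsection{Construction of nice rectangles}

\begin{proposition}\label{prop:nice}
For all small $\eps$, there are open sets $B^\pm_{\eps/4}\subset U^\pm\subset B_{\eps/2}^\pm$ such that every forward return $\gamma$ of $R=U^+\times U^-$ satisfies $\gamma U^+\subset U^+$ and $\gamma^{-1}U^-\subset U^-$.
\end{proposition}

\begin{proof}
For $y,\gamma^{-1}y\in B_\eps^-$, put $j_y(\gamma)=-\log|\det D_y\gamma^{-1}|$. Then $j_y(\gamma\gamma')=j_y(\gamma)+j_{\gamma^{-1}y}(\gamma')$. Moreover, $j_y(\gamma)>0$ if $\gamma$ is forward, and $j_y(\gamma)<0$ if $\gamma^{-1}$ is forward.

\emph{Claim.} Let $y\in B_\eps^-$ and let $E\subset\Gamma$ be a finite set containing $e$. Suppose that $\gamma^{-1}y\in B^-_\eps$ and $j_y(\gamma)\ge0$ for all $\gamma\in E$. If $EB^+_{\eps/4}$ is connected, then it lies in $B^+_{\eps/2}$.

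We use induction on $\#E$. The elements of $E\cap L$ are nonnegative powers of $\gamma_0$, so $(E\cap L)B^+_{\eps/4}=B^+_{\eps/4}$. Let $E'B^+_{\eps/4}$, with $E'\subset E\setminus L$, be a component of $(E\setminus L)B^+_{\eps/4}$. It meets $B^+_{\eps/4}$. Choose $\gamma\in E'$ minimizing $j_y$. The induction hypothesis applies to $\gamma^{-1}E'$ and $\gamma^{-1}y$, and gives $E'B^+_{\eps/4}\subset\gamma B^+_{\eps/2}$. Hence $\gamma$ is a return of $B^+_\eps\times B^-_\eps$. It is forward because $j_y(\gamma)\ge0$. Therefore $\gamma B^+_{\eps/2}$ has diameter at most $\eps/4$, and the claim follows.

Let $\mathcal M$ be the monoid generated by the forward returns of $B^+_{\eps/2}\times B^-_{\eps/2}$. By Lemma \ref{lem:forward}(2), each generator $\gamma$ satisfies
\begin{equation}\label{eq:balls}
\gamma B^+_\eps\subset B^+_\eps,\qquad\gamma^{-1}B^-_\eps\subset B^-_\eps .
\end{equation}
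So every element of $\mathcal M$ satisfies the conditions of the claim with $y=e^-$. Let $U^+$ be the component of $\mathcal MB^+_{\eps/4}$ containing $e^+$. Each of its points is joined to $e^+$ by a finite chain of translates, so $U^+\subset B^+_{\eps/2}$. Symmetrically, the component $U^-$ of $\mathcal M^{-1}B^-_{\eps/4}$ containing $e^-$ lies in $B^-_{\eps/2}$.

If $\gamma$ is a forward return of $R$, then $\gamma U^+$ is a connected subset of $\mathcal MB^+_{\eps/4}$ meeting $U^+$. Hence $\gamma U^+\subset U^+$. The same argument applies to $U^-$.
\end{proof}

We call $R$ a \emph{nice rectangle}, and we also write $R$ and $\overline R$ for the intersections of these sets with $\LL$. Let $\Gamma_+$ be the set of forward returns of $R$. Let $S$ be the set of elements of $\Gamma_+$ which are not products of two elements of $\Gamma_+$. By \eqref{eq:conv},
\begin{equation}\label{eq:b}
b(\gamma,x)=\mu_\Theta(\gamma)+O(1)\qquad(\gamma\in\Gamma_+,\ x\in B^+_\eps).
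\end{equation}

\begin{lemma}\label{lem:free}
\begin{enumerate}
\item $\Gamma_+$ is a semigroup, freely generated by $S$.
\item $\Gamma(R,\emptyset)=\Gamma_+\cup\{e\}$ and $\Gamma(R,R)=S\cup\{e\}$.
\item $\Gamma\subset F\Gamma_+F$ for some $F$. Hence $\Gamma_+$ is Zariski dense and $\delta_\psi(\Gamma_+)=1$.
\item $\sum_{s\in S}e^{-|s|}<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\gamma$ is a product of elements of $\Gamma_+$, then $(\gamma e^+,e^-)\in R\cap\gamma R$, and the time of this visit is positive. So $\gamma\in\Gamma_+$. The number of factors is at most $\tau(\gamma,e^+)/c_*$, so $S$ generates $\Gamma_+$. Suppose that $s\gamma=s'\gamma'$ with $s,s'\in S$ and $\gamma,\gamma'\in\Gamma_+\cup\{e\}$. Then $(s\gamma e^+,e^-)\in sR\cap s'R$. Thus $s^{-1}s'\in\Gamma_+\cup\Gamma_+^{-1}\cup\{e\}$, which forces $s=s'$.

(2) A return of $R$ is forward exactly when its time is positive. This gives the first equality. For $z\in R\cap\gamma R$, it also shows that the visits $g$ to $R$ at times in $(0,t_z(\gamma))$ satisfy $g,g^{-1}\gamma\in\Gamma_+$. Conversely, every such $g$ is a visit at such a time by Proposition \ref{prop:nice}.

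(3) This follows from (2) and Lemma \ref{lem:connect}.

(4) By \eqref{eq:b}, $|s_1\cdots s_n|\le\sum(|s_i|+C)$. If the series diverged, then $\sum_Se^{-a(|s|+C)}>1$ for some $a>1$. By freeness we would get $\delta_\psi(\Gamma_+)\ge a$.
\end{proof}

We regard elements of $\Gamma_+\cup\{e\}$ as words in $S$, and write $n(\gamma)$ for the word length. Each $\gamma\in\Gamma_+$ is loxodromic with $\gamma^\pm\in\overline{U^\pm}$, and $c(\gamma,\gamma^+)=(\exp\lambda(\gamma),m)$ with $m\in h_\gamma$. Conversely, a loxodromic element with $(\gamma^+,\gamma^-)\in R$ lies in $\Gamma_+$.

\subsection{Exponential tails}

The next argument is in the spirit of the growth gap theorems of \cite{DOP,Yan}.

\begin{proposition}\label{prop:tails}
Suppose that $\Gamma$ has a gap at infinity. Then $\delta_\psi(\Gamma(Q,O))<1$ for every compact $Q$ and every nonempty open $O$. In particular, $\delta_\psi(S)<1$ for every nice rectangle.
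\end{proposition}

\begin{proof}
Let $Q_0$ be as in Definition \ref{def:gap}. We may enlarge $Q$ so that its interior contains $Q_0$. Lemma \ref{lem:connect} and \eqref{eq:margin} then give $\Gamma(Q,Q)\subset F\Gamma(Q_0,Q_0)F$, so $\delta_\psi(\Gamma(Q,Q))<1$. Next choose a nice rectangle with $\overline R\subset O$. The same two statements give $\Gamma(Q,O)\subset F\Gamma(R,R)F$. By Lemma \ref{lem:free},
\begin{equation}\label{eq:convergent}
\sum_{\gamma\in\Gamma(Q,O)}e^{-|\gamma|}<\infty .
\end{equation}

For $t>0$, let $E_t$ be the set of $p\in\Gamma(Q,O)$ such that $|p|\ge t-C_Q$ and $p\in p'\Gamma(Q,Q)$ for some $p'$ with $|p'|\le t+C_Q$. Then $\delta_\psi(E_t)<1$. By \eqref{eq:convergent}, we can fix $t$ so that $\sum_{E_t}e^{-(|p|-C_Q)}<1$. By continuity, there is $a<1$ with
\[\sum_{p\in E_t}e^{-a(|p|-C_Q)}<1 .\]

Take $\gamma\in\Gamma(Q,O)$ with a witness. Starting from $e$, repeatedly pass to the first visit to $Q$ which is at least $t$ units of time later, for as long as time at least $t$ remains. This writes $\gamma=p_1\cdots p_kp_*$ with $|p_*|\le t+C_Q$. Each $p_i$ lies in $E_t$, as one sees by cutting it at its last visit before time $t$. Also $|\gamma|\ge\sum(|p_i|-C_Q)-C_Q$ by \eqref{eq:time}. So $\sum_{\Gamma(Q,O)}e^{-a|\gamma|}$ is bounded by a convergent geometric series.

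The last assertion follows from $S\subset\Gamma(\overline R,R)$.
\end{proof}

\section{Non-integrability at root-adapted scales}\label{sec:NI}

\subsection{Expansion of the cocycle}

Group the roots by their coefficients on $\Theta$. This gives $L$-invariant gradings $\fn=\bigoplus\fn_\beta$ and $\fn^+=\bigoplus\fn_\beta^+$, indexed by the nonzero $\beta\in\mathbb Z_{\ge0}^\Theta$. We write $X_\beta$ for the components of a vector $X$. We use the following standard facts, which hold because the simple root spaces generate the nilradical of a minimal parabolic subalgebra.

The algebras $\fn$ and $\fn^+$ are generated by their pieces $\fn_\alpha$ and $\fn_\alpha^+$ of degree one, where $\alpha\in\Theta$. The space $\fn_\alpha^+$ is generated from the root space $\fg_{-\alpha}$ by brackets with root spaces of $L$. For $I\subset\Theta$, let $\fn_I$ and $\fn_I^+$ be the sums of the pieces whose degree is supported in $I$. Then
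\[\fg_I=\fn_I^+\oplus\sum_{\alpha\in I}[\fn_\alpha,\fn_\alpha^+]\oplus\fn_I\]
is a subalgebra, and $\fg_\Theta$ is the sum of the simple ideals of $\fg$ having a root in $\Theta$.

Let $\fh$ be the Lie algebra of $H$, with an $\Ad(H)$-invariant inner product. Put
\[\fh_\alpha=\pr[\fn_\alpha,\fn^+_\alpha],\qquad\fh_I=\sum_{\alpha\in I}\fh_\alpha .\]
These are $\Ad(H)$-invariant subspaces. We have $\fa_\Theta\subset\fh_\Theta$, and $\fh$ is the direct sum of $\fh_\Theta$ and the compact simple ideals of $\fg$. Since $\pr$ kills the ideal generated by the root spaces of $L$, the Jacobi identity gives
\begin{equation}\label{eq:halpha}
\fh_\alpha=\pr[\fn_\alpha,\fg_{-\alpha}].
\end{equation}

From now on, $\pi$ is an irreducible unitary representation of $H$ on a space $V$. Thus $\pi=e^{i\xi}\otimes\varrho$, where $\xi\in\fa_\Theta^*$ and $\varrho$ is an irreducible representation of $M_\Theta$. Constants never depend on $\pi$ unless we say so. Put
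\[|\pi|_\alpha=\|d\pi|_{\fh_\alpha}\|,\qquad|\pi|=\max_{\alpha\in\Theta}|\pi|_\alpha .\]
The Casimir operator of $\fh_\alpha$ commutes with $\pi(H)$, so it is scalar. Hence, for an orthonormal basis $(Z_i)$ of $\fh_\alpha$,
\begin{equation}\label{eq:casimir}
\sum_i\|d\pi(Z_i)v\|^2\ge|\pi|_\alpha^2\|v\|^2\qquad(v\in V).
\end{equation}

For small $Y\in\fn$ and $X\in\fn^+$, let $B(Y,X)=c(\exp Y,X)\in H$.

\begin{lemma}\label{lem:expansion}
Let $l\in L$, and suppose that $k_\alpha=\|\Ad(l)|_{\fn_\alpha^+}\|\le1$ for all $\alpha\in\Theta$. Put $k=\max k_\alpha$ and $\omega=\max|\pi|_\alpha k_\alpha$. For $X,Y$ in fixed small balls, we have $\log B(Y,\Ad(l)X)\in\fh_\Theta$ and
\[d\pi\big(\log B(Y,\Ad(l)X)\big)=d\pi\Big(\sum_{\alpha\in\Theta}\pr[Y_\alpha,\Ad(l)X_\alpha]\Big)+O(k\omega)=O(\omega).\]
\end{lemma}

\begin{proof}
For $t\in[0,1]^\Theta$, let $\Delta_t$ act on $\fn^+_\beta$ by the scalar $\prod t_\alpha^{\beta_\alpha}$. The space $\fn_\beta^+$ is spanned by brackets of vectors of degree one. Therefore $\Ad(l)X=\Delta_{(k_\alpha)}X'$ with $\|X'\|\le C\|X\|$. The function $\Xi(t)=\log B(Y,\Delta_tX')$ is smooth on the cube, with uniformly bounded derivatives of each order, and $\Xi(0)=0$. We have $\partial_\alpha\Xi(0)=\pr[Y_\alpha,X'_\alpha]$, because $[Y_\alpha,X'_\alpha]$ is the component of degree zero of $e^{\operatorname{ad}Y}X'_\alpha$.

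If $t$ is supported in $I$, then $\Xi(t)\in\fh_I$. To see this, write $\exp Y=n_1n_2$, where $\log n_1\in\fn_I$ and $\log n_2$ lies in the sum of the remaining pieces of $\fn$. That sum is normalized by $\fn_I^+$, which contains $\Delta_tX'$. So $n_2$ does not affect $B$. The product $n_1\exp(\Delta_tX')$ lies in the local group of $\fg_I$, and the assertion follows.

By inclusion--exclusion, $\Xi=\sum_{I\ne\emptyset}\Xi_I$, where
\[\Xi_I(t)=\sum_{J\subset I}(-1)^{\#(I\setminus J)}\,\Xi(t1_J)\in\fh_I .\]
Each $\Xi_I$ is a mixed difference, so $\|\Xi_I(t)\|\le C\prod_{\alpha\in I}t_\alpha$. Also $\|d\pi|_{\fh_I}\|\le C\max_{\alpha\in I}|\pi|_\alpha$. At $t=(k_\alpha)$, the terms with $\#I\ge2$ therefore contribute $O(k\omega)$. For $I=\{\alpha\}$ we have $\Xi_I(t)=t_\alpha\partial_\alpha\Xi(0)+O(t_\alpha^2)$ inside $\fh_\alpha$. This proves the lemma.
\end{proof}

We now fix a nice rectangle with $\eps$ small enough for Lemma \ref{lem:expansion} to apply below. For a word $\gamma$, put
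\[\kappa_\alpha(\gamma)=\sup_{x\in B^+_\eps}\|\Ad(l(\gamma,x))|_{\fn_\alpha^+}\|,\quad\kappa(\gamma)=\max_\alpha\kappa_\alpha(\gamma),\quad\omega_\pi(\gamma)=\max_\alpha|\pi|_\alpha\kappa_\alpha(\gamma).\]
By \eqref{eq:balls}, each $\kappa_\alpha$ is submultiplicative, and $\kappa_\alpha(\gamma)\le\theta^{n(\gamma)}$. It is comparable to $\|\Ad(l_\gamma)|_{\fn^+_\alpha}\|$. By \eqref{eq:conv}, $\kappa(\gamma)\to0$ as $\gamma$ leaves every finite set.

Let $w,\gamma$ be words and let $x\in B_\eps^+$. Then $\exp(\gamma x)=n_\gamma^+\exp(\Ad(l_\gamma)X)$, where $X$ is the coordinate of the point $n_\gamma x$. Decomposing $n_wn_\gamma^+$ in $N^+LN$, we obtain
\begin{equation}\label{eq:formula}
c(w,\gamma x)=c(w,\gamma e^+)\,B(Y,\Ad(l_\gamma)X),
\end{equation}
where $Y$ is the coordinate of the point $(n_\gamma^+)^{-1}w^{-1}e^-$. Hence, for $x,x'\in B^+_\eps$,
\begin{equation}\label{eq:upper}
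\begin{aligned}
\|\pi(c(w,\gamma x))-\pi(c(w,\gamma x'))\|&\le C\omega_\pi(\gamma),\\
\|b(w,\gamma x)-b(w,\gamma x')\|&\le C\kappa(\gamma).
\end{aligned}
\end{equation}

\subsection{The lower bound}

Let $\Sigma=S^\N$. When a sequence $x=(s_1,s_2,\dots)$ is an argument of a cocycle, it stands for the point $\lim s_1\cdots s_ne^+$.

\begin{proposition}\label{prop:NI}
There are $c_0\in(0,1)$, points $x_0,\dots,x_{k_0}\in\Sigma$ and, for each large $m$, words $w_0,\dots,w_{k_0}$ of length $m$, with the following property. For a word $\gamma$, put
\[T_{ij}=\pi\big(c(w_j,\gamma x_i)^{-1}c(w_j,\gamma x_0)\big).\]
If $\kappa(\gamma)\le c_0$ and $\omega_\pi(\gamma)\le c_0$, then
\[\max_{i,j}\|(T_{ij}-T_{i0})v\|\ge c_0\,\omega_\pi(\gamma)\|v\|\qquad\text{for all }v\in V.\]
\end{proposition}

\begin{proof}
The image of $\Sigma$ in $\F$ is invariant under $\Gamma_+$, so it is Zariski dense. For each $n\in N$ near $e$, the degree one part of its translate by $n$ is therefore not contained in a proper affine subspace of $\bigoplus_\alpha\fn_\alpha^+$. By compactness, finitely many points $x_i$ have this property uniformly in $n$. Let $X_i$ be the coordinate of $n_\gamma x_i$. Then every unit vector of $\bigoplus\fn^+_\alpha$ is a linear combination of the degree one parts of the $X_0-X_i$, with coefficients bounded independently of $\gamma$.

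The same argument applies to the set of points $\lim s_1^{-1}\cdots s_m^{-1}e^-$. It selects finitely many sequences, and we let the $w_j$ be the corresponding words $s_m\cdots s_1$. Let $Y_j$ be the coordinate of $(n^+_\gamma)^{-1}w_j^{-1}e^-$. For all large $m$, the degree one parts of the $Y_j-Y_0$ span $\bigoplus\fn_\alpha$ in the same uniform sense.

Write $\omega=\omega_\pi(\gamma)$ and $\mathcal B(Y,X)=\sum_\alpha\pr[Y_\alpha,\Ad(l_\gamma)X_\alpha]$. By \eqref{eq:formula} and Lemma \ref{lem:expansion},
\[T_{ij}-T_{i0}=d\pi\big(\mathcal B(Y_j-Y_0,X_0-X_i)\big)+O\big(\omega(\omega+\kappa(\gamma))\big).\]
By bilinearity, it suffices to find bounded vectors $X,Y$ of degree one with $\|d\pi(\mathcal B(Y,X))v\|\ge c\,\omega\|v\|$, and then to take $c_0$ small.

Choose $\alpha$ with $\omega=|\pi|_\alpha\kappa_\alpha(\gamma)$. Take a Cartan decomposition $l_\gamma=k_1\exp(a)k_2$ in $L$, with $a\in\fa$ nonnegative on $\Pi\setminus\Theta$. The largest eigenvalue of $\Ad(\exp a)$ on $\fn^+_\alpha$ is $e^{-\alpha(a)}$, so $e^{-\alpha(a)}\asymp\kappa_\alpha(\gamma)$. For $Y\in\fn_\alpha$ and $X\in\fg_{-\alpha}$,
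\[\mathcal B(\Ad(k_1)Y,\Ad(k_2^{-1})X)=e^{-\alpha(a)}\Ad(\pr k_1)\pr[Y,X].\]
By \eqref{eq:halpha}, finitely many fixed vectors $\pr[Y,X]$ span $\fh_\alpha$. The required bound now follows from \eqref{eq:casimir}.
\end{proof}

\section{Spectral bounds for transfer operators}\label{sec:transfer}

In this section we assume that $\sum_\Gamma e^{-|\gamma|}=\infty$ or that $\Gamma$ has a gap at infinity.

\subsection{Transfer operators}

For distinct $x,y\in\Sigma$, let $x\wedge y$ be their longest common prefix and put $d_0(x,y)=\kappa(x\wedge y)$. Let $[\gamma]\subset\Sigma$ be the set of sequences beginning with $\gamma$. On the Banach space of bounded $d_0$-Lipschitz functions $\Sigma\to V$, define
\[\cL_{\zeta,\pi}f(x)=\sum_{s\in S}W(s,x)f(sx),\qquad W(\gamma,x)=e^{-\zeta\tau(\gamma,x)}\pi(c(\gamma,x))^{-1}.\]
The $n$-th power is given by the same formula, summed over words of length $n$. Note that $\cL_{a+it,\pi}=\cL_{a,\,e^{it\psi}\otimes\pi}$. By Lemma \ref{lem:free}(4) and \eqref{eq:upper}, $\cL_{\zeta,\pi}$ is continuous in $\zeta$ on $\Re\zeta\ge1$. It is holomorphic on $\Re\zeta>\delta_\psi(S)$.

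We recall the Ruelle--Perron--Frobenius theorem for the full shift on a countable alphabet \cite[Chapter 2]{MU}. Let $a$ be real with $\sum_Se^{-a|s|}<\infty$. Then $\cL_{a,1}$ has a leading eigenvalue $r(a)>0$, with an eigenfunction $\mathsf h_a\asymp1$. Put
\[p(w,x)=r(a)^{-n(w)}e^{-a\tau(w,x)}\frac{\mathsf h_a(wx)}{\mathsf h_a(x)},\qquad\cP_\pi f(x)=\sum_{s\in S}p(s,x)\pi(c(s,x))^{-1}f(sx),\]
and $\cP=\cP_1$. Then $\cP1=1$, and there is a probability measure $\nu$ with $\cP^*\nu=\nu$ and $\nu([\gamma])\asymp r(a)^{-n(\gamma)}e^{-a|\gamma|}$. For Lipschitz $f$, the functions $\cP^nf$ converge to $\nu(f)$ uniformly and exponentially fast.

By \eqref{eq:upper}, the functions $\log\mathsf h_a$ and $\log p(w,\cdot)$ are $d_0$-Lipschitz, uniformly in $w$. Hence
\begin{equation}\label{eq:LY}
\Lip(\cP_\pi^nf)\le C(1+|\pi|)\|f\|_\infty+C\theta^n\Lip(f).
\end{equation}
These constants are uniform for $a$ in a compact interval. It follows that $\cP$ has a spectral gap on our Banach space. Moreover, $\|\cP_\pi^{2n}f\|\le C_\pi(\|f\|_{L^1(\nu)}+\theta_1^n\|f\|)$ for some $\theta_1<1$. The unit ball is relatively compact in $L^1(\nu)$. By Hennion's theorem \cite{Hen}, $\cP_\pi$ has essential spectral radius less than $1$.

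We have $\sum_{n(\gamma)=n}e^{-a|\gamma|}\asymp r(a)^n$, and $r$ is continuous. So Lemma \ref{lem:free}(3) gives $r(1)=1$ under either of our assumptions. In particular, a gap at infinity implies that $\sum_\Gamma e^{-|\gamma|}=\infty$.

\subsection{Bounded frequencies}

\begin{lemma}\label{lem:low}
The operator $1-\cL_{1,\pi}$ is invertible unless $\pi$ is trivial on $A_\Theta\times M_\Gamma$.
\end{lemma}

\begin{proof}
If it is not invertible, then $\cP_\pi f=f$ for some $f\ne0$, where $a=1$. The inequality $\|f(x)\|\le(\cP^n\|f(\cdot)\|)(x)$ shows that $\|f(x)\|$ is constant. By strict convexity of the norm on $V$,
\begin{equation}\label{eq:eigen}
f(wx)=\pi(c(w,x))f(x)\qquad\text{for all }w,x.
\end{equation}
Fix a word $\gamma$ long enough for Proposition \ref{prop:NI} to apply. By \eqref{eq:eigen},
\[\|f(\gamma x_i)-T_{ij}f(\gamma x_0)\|=\|f(w_j\gamma x_i)-f(w_j\gamma x_0)\|=O_f(\theta^m).\]
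Letting $m\to\infty$ gives $\omega_\pi(\gamma)=0$, so $|\pi|=0$. Thus $\pi$ is trivial on $\exp\fh_\Theta\supset A_\Theta$, and $\pi(c(w,x))=\pi(\pr l_w)$ does not depend on $x$. Taking $w$ long in \eqref{eq:eigen}, we see that $f$ is a constant $v$. So $v$ is fixed by $\pi(\pr l_w)$ for every $w\in\Gamma_+$.

We claim that $\dim V=1$. Write $G=G'K_0$, where $G'$ and $K_0$ are the products of the noncompact and of the compact simple factors. Then $L=(L\cap G')K_0$. The representation $\pi\circ\pr$ is trivial on the identity component of $L\cap G'$. The group of components of $L\cap G'$ is abelian \cite[Theorem 7.53]{Kna}. So $L\cap G'$ acts by scalars, by Schur's lemma. If $K_1$ is the stabilizer of $\C v$ in $K_0$, it follows that $\Gamma_+\subset G'K_1$. Compact linear groups are algebraic and $\Gamma_+$ is Zariski dense, so $K_1=K_0$. This proves the claim. Hence $\pi(\pr l_w)=1$ for all $w\in\Gamma_+$.

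Finally, let $\gamma=glg^{-1}$ be any loxodromic element of $\Gamma$. Choose $f_1,f_2\in\Gamma$ with $f_1\gamma^+\in U^+$ and $f_2^{-1}\gamma^-\in U^-$. As in Lemma \ref{lem:connect}, $w_n=f_1\gamma^nf_2$ lies in $\Gamma_+$ for large $n$. Write $f_1g=n_1^+l_1n_1$ and $g^{-1}f_2=n_2^+l_2n_2$. Since $l^nn_2^+l^{-n}\to e$, we have $l_{w_n}=l_1l'_nl^nl_2$ with $l'_n\to e$. So the sequence $\pi(\pr l)^n$ converges, which forces $\pi(\pr l)=1$. Thus $\pi$ is trivial on every holonomy.
\end{proof}

\subsection{Large frequencies}

\begin{theorem}\label{thm:dolgopyat}
Suppose that $\Gamma$ has a gap at infinity and $\psi$ is positive. There are $\eta,R_0,C>0$ and $\rho<1$ such that
\[\|\cL_{a,\pi}^n\|\le C|\pi|^3\rho^n\qquad\text{whenever }|a-1|\le\eta,\ |\pi|\ge R_0,\ n\ge0.\]
\end{theorem}

\begin{proof}
Let $a$ range over a compact neighborhood of $1$ in $(\delta_\psi(S),\infty)$. Since $r(a)\to1$ as $a\to1$, it suffices to prove the bound for $\cP_\pi$, uniformly in $a$. Put
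\[D(\gamma)=\max_\alpha(1+|\pi|_\alpha)\kappa_\alpha(\gamma),\qquad d(x,y)=D(x\wedge y).\]
Then $\max(\kappa,\omega_\pi)\le D\le\kappa+\omega_\pi$. Adding a letter at either end of a word multiplies $D$ by at most $\theta$.

\textbf{Step 1:} We bound the probability of a large jump.

The map $\Ad(l(s,x))|_{\fn_\alpha^+}$ has norm at most $1$, and its determinant has modulus $e^{-\alpha(b(s,x))\dim\fn_\alpha^+}$. By \eqref{eq:b} and positivity of $\psi$, its inverse has norm at most $Ce^{C|s|}$. Hence
\begin{equation}\label{eq:jump}
D(\gamma s)\ge C^{-1}e^{-C|s|}D(\gamma).
\end{equation}
Also $\nu([\gamma s])\asymp e^{-a|s|}\nu([\gamma])$. By Proposition \ref{prop:tails}, there is $\beta\in(0,1)$ such that for all words $\gamma$ and all $\delta>0$,
\begin{equation}\label{eq:overshoot}
\sum_{s:\,D(\gamma s)<\delta}\nu([\gamma s])\le C\big(\delta/D(\gamma)\big)^\beta\nu([\gamma]).
\end{equation}

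\textbf{Step 2:} We define an invariant class of majorants.

Let $E\ge2$. We call a pair of functions $f:\Sigma\to V$ and $q:\Sigma\to(0,\infty)$ \emph{admissible} if for all $x,y$:
\begin{enumerate}
\item[(a)] $q(x)\le(1+Ed(x,y))^{\beta/4}q(y)$;
\item[(b)] $\|f(x)\|\le q(x)$;
\item[(c)] $\|f(x)-f(y)\|\le Ed(x,y)q(x)$ whenever $d(x,y)\le1$.
\end{enumerate}
Let $m$ satisfy $E\theta^m\le1$. For an admissible pair, put
\[\tilde f=\cP_\pi^mf,\qquad\tilde q=(\cP^mq^2)^{1/2}.\]
Then $\|\tilde f\|\le\tilde q$ and $\nu(\tilde q^2)=\nu(q^2)$. Write $d=d(x,y)$. For words $w$ of length $m$ we have $Ed(wx,wy)\le d$. Using \eqref{eq:upper} and $d_0\le\min(1,d)$, we get
\begin{equation}\label{eq:regular}
\begin{aligned}
\tilde q(x)&\le e^{C_1\min(1,d)}(1+d)^{\beta/4}\tilde q(y),\\
\|\tilde f(x)-\tilde f(y)\|&\le C_1d\,\tilde q(x)\qquad\text{if }d\le1,
\end{aligned}
\end{equation}
where $C_1$ does not depend on $E$ or $m$. Now fix $E\ge2C_1$ so large that
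\[e^{(C_1+1)\min(1,d)}(1+d)^{\beta/4}\le(1+Ed)^{\beta/4}\qquad\text{for all }d\ge0.\]
This is possible because $(1+Ed)/(1+d)\ge((E+1)/2)^{\min(1,d)}$. Then $(\tilde f,\chi\tilde q)$ is admissible for every $\chi:\Sigma\to[\frac12,1]$ satisfying
\begin{equation}\label{eq:chi}
\|\tilde f\|\le\chi\tilde q,\qquad|\log\chi(x)-\log\chi(y)|\le\min(1,d(x,y)).
\end{equation}

\textbf{Step 3:} We show that most of the mass lies at the correct scale.

Call $\gamma$ a \emph{stopping word} if $D(\gamma)\le c_0$ and $D>c_0$ on all its proper prefixes. The sets $[\gamma]$ of stopping words partition $\Sigma$. Call a stopping word \emph{good} if $D(\gamma)\ge\delta$, and let $\mathcal E$ be the union of the sets $[\gamma]$ over the other stopping words. Since $\tilde q$ satisfies (a), the bound \eqref{eq:overshoot} gives
\begin{align*}
\int_{\mathcal E}\tilde q^2\,d\nu&\le C\sum_{D(\gamma)>c_0}\Big(\frac{\delta}{D(\gamma)}\Big)^\beta(1+ED(\gamma))^{\beta/2}\int_{[\gamma]}\tilde q^2\,d\nu\\
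&\le C'\delta^\beta\int_\Sigma\tilde q(x)^2\sum_{\gamma:\ x\in[\gamma],\ D(\gamma)>c_0}D(\gamma)^{-\beta/2}\,d\nu(x)\le C''\delta^\beta\nu(\tilde q^2).
\end{align*}
The last inequality holds because $D$ decreases geometrically along the prefixes of $x$. Fix $\delta$ with $C''\delta^\beta\le\frac12$. This choice does not depend on $m$.

A stopping word has $\min_\alpha\kappa_\alpha(\gamma)\le1/|\pi|$, so it leaves every finite set as $|\pi|\to\infty$. Choose $R_0\geq 1$ so that $\kappa(\gamma)\le\delta/2$ for all stopping words when $|\pi|\ge R_0$. Good words then satisfy the hypotheses of Proposition \ref{prop:NI}, and $\omega_\pi(\gamma)\ge\delta/2$.

\textbf{Step 4:} We find cancellation inside each good word.

For $n(w)=m$, put $f_w(x)=\pi(c(w,x))^{-1}f(wx)$. Since $\tilde f=\sum_wp(w,\cdot)f_w$, we have the variance identity
\begin{multline}\label{eq:variance}
\tilde q(x)^2-\|\tilde f(x)\|^2\\=\sum_{n(w)=m}p(w,x)\Big(q(wx)^2-\|f(wx)\|^2+\|f_w(x)-\tilde f(x)\|^2\Big).
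\end{multline}
Let $p_0>0$ be a lower bound for the functions $p(w_j,\cdot)$, and let $0<\eps_0\le p_0/2$. Let $\gamma$ be good, and suppose that $\|\tilde f\|^2\ge(1-\eps_0)\tilde q^2$ at all the points $\gamma x_i$. By \eqref{eq:variance}, at each of these points $x$ we have
\[\|f_{w_j}(x)-\tilde f(x)\|\le\sqrt{\eps_0/p_0}\,\tilde q(x),\qquad q(w_jx)\le3\tilde q(x).\]
By (c),
\[\|f_{w_j}(\gamma x_i)-T_{ij}f_{w_j}(\gamma x_0)\|=\|f(w_j\gamma x_i)-f(w_j\gamma x_0)\|\le3E\theta^m\tilde q(\gamma x_0).\]
Also $\tilde q(\gamma x_i)\le C\tilde q(\gamma x_0)$ by \eqref{eq:regular}. Combining these bounds gives
\[\|\tilde f(\gamma x_i)-T_{ij}\tilde f(\gamma x_0)\|\le C\big(E\theta^m+\sqrt{\eps_0/p_0}\big)\tilde q(\gamma x_0)\qquad\text{for all }i,j.\]
Apply Proposition \ref{prop:NI} to $v=\tilde f(\gamma x_0)$, which has norm at least $\tilde q(\gamma x_0)/2$. We obtain
\[c_0\delta/4\le2C\big(E\theta^m+\sqrt{\eps_0/p_0}\big).\]
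Fix $m$, and then $\eps_0$, so that this is false.

Thus every good $\gamma$ has an index $i$ with $\|\tilde f(\gamma x_i)\|\le(1-\eps_0/2)\tilde q(\gamma x_i)$. Let $u_i$ consist of the first $k$ letters of $x_i$. By \eqref{eq:regular}, we can fix $k$ so that $\|\tilde f\|\le(1-\eps_0/4)\tilde q$ on $[\gamma u_i]$. There are finitely many words $u_i$. By \eqref{eq:jump} and the Gibbs property, there is $\delta_1\in(0,1)$ with $D(\gamma u_i)\ge\delta_1$ and $\nu([\gamma u_i])\ge\delta_1\nu([\gamma])$.

\textbf{Step 5:} We iterate.

Let $J$ be the union of the sets $[\gamma u_i]$ just chosen, one for each good $\gamma$. If $x\in J$ and $y\notin J$, then $d(x,y)\ge\delta_1$. Hence $\chi=\exp(-\min(\delta_1,\eps_0/4)1_J)$ satisfies \eqref{eq:chi}. The function $\tilde q$ varies by a bounded factor on each good $[\gamma]$. So Step 3 gives $\int_J\tilde q^2d\nu\ge c\,\nu(\tilde q^2)$. We have therefore produced an admissible pair $(\cP_\pi^mf,\chi\tilde q)$ with
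\[\nu((\chi\tilde q)^2)\le(1-\eps_1)\nu(q^2),\]
where $\eps_1>0$ does not depend on $a$, $\pi$, $f$ or $q$.

If $f$ has Lipschitz norm at most $1$, then $(f,1)$ is admissible. After $n$ steps we get an admissible pair $(\cP_\pi^{mn}f,q_n)$ with $\nu(q_n^2)\le(1-\eps_1)^n$. Since $d\le(1+|\pi|)d_0\le1+|\pi|$, condition (a) gives $\sup q_n\le C|\pi|(1-\eps_1)^{n/2}$. Conditions (b) and (c) then give $\|\cP_\pi^{mn}f\|\le C|\pi|^2(1-\eps_1)^{n/2}$. The remaining powers are handled by \eqref{eq:LY}.
\end{proof}

\begin{corollary}\label{cor:resolvent}
Assume in addition that $G$ has no compact factors. For every $\eps_0>0$ there are $\eta,C>0$ such that
\[\|(1-\cL_{a,\pi})^{-1}\|\le C(1+|\pi|)^3\]
for all $|a-1|\le\eta$ and all $\pi=e^{i\xi}\otimes\varrho$ such that $\|\xi\|\ge\eps_0$ or $\varrho$ is nontrivial on $M_\Gamma$. For general $G$, the same holds for each fixed $\varrho$.
\end{corollary}

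\begin{proof}
Without compact factors we have $\fh_\Theta=\fh$. So the condition $|\pi|\le R_0$ leaves finitely many $\varrho$ and a compact set of $\xi$. For these we use Lemma \ref{lem:low} and continuity. For the other $\pi$ we use Theorem \ref{thm:dolgopyat}. When $\varrho$ is fixed, we only need $\fa_\Theta\subset\fh_\Theta$.
\end{proof}

\section{Joint equidistribution with respect to $\psi$-circumferences}\label{sec:proofs}

\subsection{Preparatory lemmas}

We first record the input which identifies our main terms. It combines Theorems 1.1, 1.3 and 1.5 of \cite{BCZZb}. Their non-arithmeticity hypothesis holds by Zariski density \cite{Ben}.

\begin{theorem}[\cite{BCZZb}]\label{thm:BCZZ}
If $\sum_\Gamma e^{-|\gamma|}=\infty$ and $|m_{\X}|<\infty$, then for every $\bar f\in C_c(\LL)$,
\[\lim_{T\to\infty}e^{-T}\sum_{\gamma\textup{ loxodromic},\ \ell(\gamma)\le T}\bar f(\gamma^+,\gamma^-)=\frac{m^{(2)}(\bar f)}{|m_{\X}|}.\]
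If $\Gamma$ is relatively Anosov, then $\#\{C:\ell(C)\le T\}\sim e^T/T$.
\end{theorem}

\begin{lemma}\label{lem:finite}
If $\Gamma$ has a gap at infinity, then $\sum_\Gamma e^{-|\gamma|}=\infty$ and $|m_{\X}|<\infty$.
\end{lemma}

\begin{proof}
Divergence was proved in Section \ref{sec:transfer}. By conservativity and ergodicity, almost every pair visits $R$ at arbitrarily large positive and negative times. Consecutive visits differ by an element of $S$. So almost every point of $\X$ has the form $\Gamma(z,t)$ with $s\in S$, $z\in R\cap sR$ and $0\le t\le t_z(s)$. By conformality, $m^{(2)}(R\cap sR)\le C\nu_\psi(sU^+)\le C'e^{-|s|}$. Hence $|m_{\X}|\le C'\sum_S(|s|+C)e^{-|s|}$, which is finite by Proposition \ref{prop:tails}.
\end{proof}

A \emph{weight} is a function $\Psi:\Gamma_+\to\R$ for which there is a constant $\|\Psi\|$ satisfying two conditions. First, $|\Psi(s_1\cdots s_n)|\le\|\Psi\|\tau(s_1,e^+)$. Second, for $k\ge1$, we have $|\Psi(\gamma)-\Psi(\gamma')|\le\|\Psi\|\theta^k$ whenever $\gamma$ and $\gamma'$ have the same first $k$ letters and the same last $k$ letters. We use two weights:
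\[\Psi_{\bar f}(\gamma)=\bar f(\gamma^+,\gamma^-),\qquad\Psi_\tau(s_1\cdots s_n)=\tau\big(s_1,(s_2\cdots s_ns_1)^+\big),\]
where $\bar f$ is Lipschitz and supported in $R$. For $\Re\zeta>1$, put
\[Z(\zeta,\pi,\Psi)=\sum_{\gamma\in\Gamma_+}\Psi(\gamma)e^{-\zeta\ell(\gamma)}\tr\pi(c(\gamma,\gamma^+))^{-1}.\]
The next lemma is a two-sided form of Ruelle's lemma \cite{Rue}.

\begin{lemma}\label{lem:ruelle}
There are linear functionals $\mathcal T_{\zeta,\pi}$ on the space of bounded operators, and scalars $\mathcal R_{\zeta,\pi}$, such that
\[Z(\zeta,\pi,\Psi)=\mathcal T_{\zeta,\pi}\big((1-\cL_{\zeta,\pi})^{-1}\big)+\mathcal R_{\zeta,\pi}.\]
If $\Psi$ is bounded, then $\mathcal T$ and $\mathcal R$ are continuous in $\zeta$ on $\Re\zeta\ge1$. If $\Gamma$ has a gap at infinity, then for some $\eta>0$ and every weight $\Psi$, they are holomorphic on $1-\eta<\Re\zeta<2$, with norms at most $C\|\Psi\|(\dim\pi)(1+|\pi|+|\zeta|)^2$.
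\end{lemma}

\begin{proof}
Fix $o\in\Sigma$ and write $a=\Re\zeta$. Let $\gamma$ have length $n\ge2k$, where $k\ge1$. Let $u$ and $v$ be its first and last $k$ letters, and put $A_k(\gamma)=\Psi(uv)\tr W(\gamma,uo)$. Put $A_0=0$. By \eqref{eq:upper},
\[\|W(\gamma,\cdot)\|_{\Lip}\le C(1+|\pi|+|\zeta|)e^{-a|\gamma|}.\]
So the term of $Z$ indexed by $\gamma=s_1\cdots s_n$ differs from $A_{\lfloor n/2\rfloor}(\gamma)$ by at most
\[C\|\Psi\|(\dim\pi)(1+|\pi|+|\zeta|)\,\tau(s_1,e^+)\,\theta^{n/2}e^{-a|\gamma|}.\]
Let $\mathcal R$ be the sum of these differences over $\Gamma_+$.

It remains to sum $A_k(\gamma)-A_{k-1}(\gamma)$ over $k\ge1$ and over $\gamma=uwv$, where $u,v\in S^k$ and $w$ is an arbitrary word. The cocycle identity gives
\[\sum_wW(uwv,y)=W(v,y)\big[(1-\cL_{\zeta,\pi})^{-1}W(u,\cdot)\big](vy),\]
where the operator acts on each column. For an operator $\mathcal A$, put $G_{u,v}(y)=\tr\big(W(v,y)[\mathcal AW(u,\cdot)](vy)\big)$ and
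\[\mathcal T(\mathcal A)=\sum_{k\ge1}\sum_{u,v\in S^k}\big(\Psi(uv)G_{u,v}(uo)-\Psi(u'v')G_{u,v}(u'o)\big).\]
Here $u'$ is $u$ without its last letter, $v'$ is $v$ without its first letter, and the second term is omitted for $k=1$. The identity of the lemma holds with this $\mathcal T$. If $s_1$ is the first letter of $u$, the summand is at most
\[C\|\mathcal A\|\|\Psi\|(\dim\pi)(1+|\pi|+|\zeta|)^2\,\tau(s_1,e^+)\,\theta^ke^{-a|u|-a|v|}.\]

Under the gap assumption, $\sum_S\tau(s,e^+)e^{-a|s|}<\infty$ for $a$ near $1$. The two series are then dominated by multiples of $\sum\theta^{n/2}r(a)^n$ and $\sum\theta^kr(a)^{2k}$, which converge for $a>1-\eta$. If $\Psi$ is bounded, the factor $\tau(s_1,e^+)$ can be dropped, and both series converge locally uniformly on $\Re\zeta\ge1$ without the gap assumption.
\end{proof}

Since $M_\Gamma$ is normal, an irreducible representation $\varrho$ of $M_\Theta$ is either trivial on $M_\Gamma$ or has $\int_{M_\Gamma}\tr\varrho\,dm_\Gamma=0$. In the first case,
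\begin{equation}\label{eq:trivial}
Z(\zeta,e^{i\xi}\otimes\varrho,\Psi)=(\dim\varrho)\,Z(\zeta,e^{i\xi},\Psi).
\end{equation}

\begin{proposition}\label{prop:count}
Suppose that $\Gamma$ has a gap at infinity, $\psi$ is positive and $G$ has no compact factors. There is $\eta>0$ such that every weight $\Psi\ge0$ has a constant $\mathsf R(\Psi)$ with
\[\sum_{\gamma\in\Gamma_+,\ \ell(\gamma)\le T}\Psi(\gamma)\varphi(h_\gamma)=\mathsf R(\Psi)e^T\int_{M_\Gamma}\varphi\,dm_\Gamma+O\big(\|\Psi\|\|\varphi\|_{\Lip}e^{(1-\eta)T}\big).\]
For general $G$, this holds for each finite linear combination $\varphi$ of characters, with $\eta$ and the implied constant depending on $\varphi$.
\end{proposition}

\begin{proof}
Near $\zeta=1$, the operator $\cL_{\zeta,1}$ has a simple leading eigenvalue $r(\zeta)$, and $r'(1)=-\bar\tau<0$. Here $\bar\tau$ is the $\nu$-average of the function $sx\mapsto\tau(s,x)$. So $Z(\zeta,1,\Psi)$ has at most a simple pole at $1$. Let $\mathsf R(\Psi)=O(\|\Psi\|)$ be its residue.

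Let $\varphi$ be smooth. Expand it in characters. For $k$ large, the coefficients are summable against any fixed power of $(1+|\varrho|)\dim\varrho$, with sum $O(\|\varphi\|_{C^k})$. Apply Lemma \ref{lem:ruelle}, Corollary \ref{cor:resolvent} and \eqref{eq:trivial}. They show that
\[Z_\varphi(\zeta)=\sum_{\gamma\in\Gamma_+}\Psi(\gamma)\varphi(h_\gamma)e^{-\zeta\ell(\gamma)}\]
continues to $\Re\zeta\ge1-\eta_0$ for some $\eta_0>0$. Its only possible pole is a simple one at $1$, with residue $\mathsf R(\Psi)\int\varphi\,dm_\Gamma$. Away from the pole, it is $O(\|\Psi\|\|\varphi\|_{C^k}|\zeta|^5)$.

We conclude by the usual contour argument (compare \cite{PS}). After taking real and imaginary parts and adding a constant, we may assume that $\varphi\ge0$. The sum in the proposition is then an increasing function of $T$, and its Laplace transform is $Z_\varphi(\zeta)/\zeta$. Convolve it with a smooth bump function of width $\delta$, invert the Laplace transform, and move the contour to $\Re\zeta=1-\eta_0$. By monotonicity, we obtain the stated main term with error
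\[O\big(\|\Psi\|\|\varphi\|_{C^k}(\delta e^T+\delta^{-6}e^{(1-\eta_0)T})\big).\]
Take $\delta=e^{-\eta_0T/7}$.

For Lipschitz $\varphi$, convolve with a smooth central approximate identity at scale $\delta'$. This changes the sum by $O(\delta'\|\Psi\|\|\varphi\|_{\Lip}e^T)$, and the $C^k$ norm is at most a negative power of $\delta'$ times $\|\varphi\|_{\Lip}$. Take $\delta'=e^{-\eta'T}$ with $\eta'$ small. For a finite combination of characters no smoothing is needed, and we use the last sentence of Corollary \ref{cor:resolvent}.
\end{proof}

\subsection{Proofs of the main results}

We begin with a reduction. Let $f$ be supported in $\mathcal K$. A fixed Lipschitz partition of unity writes the lift of $f$ as $\sum_{g\in\Gamma}\tilde f\circ g$, with $\tilde f$ compactly supported. Put $\bar f(z)=\int\tilde f(z,w)\,dw$. By unfolding, $\mathsf m_\psi(f)=m^{(2)}(\bar f)$, and $V_C(f)$ is the sum of $\bar f(\gamma^+,\gamma^-)$ over the conjugacy class corresponding to $C$. Hence
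\begin{equation}\label{eq:unfold}
\mu_T(f\otimes\varphi)=\sum_{\gamma\text{ primitive loxodromic},\ \ell(\gamma)\le T}\bar f(\gamma^+,\gamma^-)\varphi(h_\gamma).
\end{equation}
By \eqref{eq:time} and $\delta_\psi(\Gamma)=1$, including the proper powers changes this sum by $O(\|\bar f\|_\infty\|\varphi\|_\infty e^{2T/3})$.

Every point of $\LL$ lies in a nice rectangle. Using another partition of unity and splitting $\bar f$ into positive and negative parts, we may assume that $\bar f\ge0$ is supported in one nice rectangle $R$. The sum over all loxodromic elements is then a sum over $\Gamma_+$ with weight $\Psi_{\bar f}$. In each of the proofs below, the statement for $\hat\mu_T$ follows from that for $\mu_T$ by partial summation.

\begin{proof}[Proof of Theorem \ref{thm:transverse}]
Part (2) follows from Lemma \ref{lem:finite} and Proposition \ref{prop:count}. Indeed, taking $\varphi=1$ and comparing with Theorem \ref{thm:BCZZ} gives $\mathsf R(\Psi_{\bar f})=m^{(2)}(\bar f)/|m_{\X}|$.

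For part (1), Theorem \ref{thm:BCZZ} bounds the measures $e^{-T}\mu_T$ locally. So we may assume that $\bar f$ is Lipschitz and $\varphi=\overline{\tr\varrho}$. If $\varrho$ is trivial on $M_\Gamma$, the claim is Theorem \ref{thm:BCZZ}. Otherwise, put
\[g(T)=e^{-T}\sum_{\gamma\in\Gamma_+,\ \ell(\gamma)\le T}\Psi_{\bar f}(\gamma)\varphi(h_\gamma).\]
Comparison with the case $\varphi=1$ shows that $g$ is bounded and that
\[\limsup_{T\to\infty}\sup_{|t|\le\delta}|g(T+t)-g(T)|=O(\delta).\]
The Laplace transform of $g$ at $\zeta-1$ is $Z(\zeta,\varrho,\Psi_{\bar f})/\zeta$. It extends continuously to $\Re\zeta\ge1$ by Lemmas \ref{lem:low} and \ref{lem:ruelle}. By the Riemann--Lebesgue lemma, the convolution of $g$ with any Fej\'er kernel tends to $0$ at infinity. The two properties of $g$ above then give $g(T)\to0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:relgap}, Theorem \ref{thm:transverse}(2) applies. It remains to see that $\eta$ does not depend on $\mathcal K$. Since $\Gamma Q=\LL$, the translates of finitely many nice rectangles cover $\LL$. The sum \eqref{eq:unfold} does not change when $\bar f$ is translated by $\Gamma$. So these finitely many rectangles suffice for every $f$.
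\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hol}]
Fix a nice rectangle $R$ and a compact $Q\supset\overline R$ with $\Gamma Q=\LL$. Call a loxodromic element $\gamma$ \emph{exceptional} if $(\gamma^+,\gamma^-)\notin\Gamma R$. If also $(\gamma^+,\gamma^-)\in Q$, then this pair is a witness for $\gamma\in\Gamma(Q,R)$. By Proposition \ref{prop:tails}, there are $O(e^{(1-\eta)T})$ such elements with $\ell(\gamma)\le T$. This bounds both the number of exceptional cylinders and the number of exceptional elements of $\Gamma_+$.

Let $\gamma\in\Gamma_+$ be nonexceptional. We claim that $z=(\gamma^+,\gamma^-)$ lies in $R$. Choose $g$ with $z\in gR$. Since $z\in\overline R$, each $\gamma^kg$ is a return of $R$, and $t_z(\gamma^kg)=k\ell(\gamma)+t_z(g)$. For $k$ large, $\gamma^kg$ is forward, so $\gamma^+\in\gamma^kgU^+\subset U^+$. For $k$ very negative, its inverse is forward, so $\gamma^-\in U^-$. This proves the claim.

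If two nonexceptional words are conjugate in $\Gamma$, the conjugating element is therefore a return of $R$. Multiplying it by a power of the first word, we may take it in $\Gamma_+$. By freeness, the two words are cyclic permutations of each other. A nonexceptional word is primitive in $\Gamma$ exactly when it is primitive as a word, since its roots have the same fixed points.

So each nonexceptional cylinder $C$ corresponds to the $n$ distinct cyclic permutations of a primitive word of length $n$. The sum of $\Psi_\tau$ over these words is $\ell(C)$. Since $0\le\Psi_\tau\le\ell$, Proposition \ref{prop:count} gives, after decreasing $\eta$,
\[\sum_{\ell(C)\le T}\ell(C)\varphi(h_C)=\mathsf R(\Psi_\tau)e^T\int_{M_\Gamma}\varphi\,dm_\Gamma+O(\|\varphi\|_{\Lip}e^{(1-\eta)T}).\]
Partial summation finishes the proof, since Theorem \ref{thm:BCZZ} shows that $\mathsf R(\Psi_\tau)=1$.
\end{proof}

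The same proofs, using the last sentence of Proposition \ref{prop:count}, give the statement in Remark \ref{rem:compact}.

\section{Joint equidistribution in shrinking windows}\label{sec:windows}

We assume the hypotheses of Theorem \ref{thm:window} and keep the rectangle of the last proof. The Fourier argument follows the pattern of Lalley \cite{Lal}. Corollary \ref{cor:resolvent} supplies the exponential error.

For a complex linear form $\phi$ near $\psi$, consider the scalar transfer operator with weight $e^{-\phi(b(s,x))}$. By positivity of $\psi$ and Proposition \ref{prop:tails}, it depends analytically on $\phi$, and so does its leading eigenvalue $r(\phi)$. For real $\phi$, Lemma \ref{lem:free}(3) shows that $r(\phi)=1$ exactly when $\delta_\phi(\Gamma)=1$. The differential of $r$ at $\psi$ is evaluation at $-\bar b$, where $\bar b$ is the $\nu$-average of $sx\mapsto b(s,x)$. This justifies the definition of $\sv$ and gives $\sv=\bar b/\bar\tau$.

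Let $\sv^\perp\subset\fa_\Theta^*$ be the annihilator of $\sv$. For small $\xi\in\sv^\perp$, the equation $r(\zeta\psi+i\xi)=1$ has a unique solution $\zeta(\xi)$ near $1$. By the standard formula for the second derivative of the leading eigenvalue \cite[Section 2.6]{MU},
\begin{equation}\label{eq:pole}
\zeta(\xi)=1-\mathcal Q(\xi)+O(\|\xi\|^3),
\end{equation}
where $2\bar\tau\mathcal Q(\xi)$ is the asymptotic variance of the centered function $\xi\circ b$. If this variance vanishes, then $\xi\circ b$ is a Lipschitz coboundary, and $1$ is an eigenvalue of $\cL_{1,e^{i\xi}}$. Lemma \ref{lem:low} then gives $\xi=0$. So $\mathcal Q$ is positive definite.

\begin{proof}[Proof of Theorem \ref{thm:window}]
Let $\varphi$ be smooth, and let $\Phi$ be a smooth function supported in the ball of radius $2$ in $\fa_\Theta$. For $\xi\in\sv^\perp$, put
\begin{align*}
\mathcal N&=\sum_{\gamma\in\Gamma_+}\Psi_\tau(\gamma)\varphi(h_\gamma)e^{-\ell(\gamma)}\Phi(\lambda(\gamma)-T\sv),\\
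Z_\varphi(\zeta,\xi)&=\sum_{\gamma\in\Gamma_+}\Psi_\tau(\gamma)\varphi(h_\gamma)e^{-\zeta\ell(\gamma)-i\xi(\lambda(\gamma))},\\
\hat\Phi(\zeta,\xi)&=\int\Phi(w)e^{(\zeta-1)\psi(w)+i\xi(w)}dw .
\end{align*}
By Fourier inversion, for $a>1$ and a constant $c_1>0$,
\[\mathcal N=c_1\int_{\sv^\perp}\int_\R\hat\Phi(a+it,\xi)\,e^{(a+it-1)T}Z_\varphi(a+it,\xi)\,dt\,d\xi .\]

Expand $\varphi$ in characters and apply Lemma \ref{lem:ruelle}, Corollary \ref{cor:resolvent} and \eqref{eq:trivial}. We can choose $\eta_0>0$, then $\eps_0>0$, then $\eta_1\in(0,\eta_0]$, so that the following holds.
\begin{itemize}
\item If $\|\xi\|\le\eps_0$, the only pole of $Z_\varphi(\cdot,\xi)$ in $\Re\zeta\ge1-\eta_0$ is $\zeta(\xi)$, and $1-\eta_0/2\le\Re\zeta(\xi)\le1-\mathcal Q(\xi)/2$. The residue is $\mathsf R_\xi\int\varphi\,dm_\Gamma$.
\item If $\|\xi\|>\eps_0$, there is no pole in $\Re\zeta\ge1-\eta_1$.
\item Away from the poles, $Z_\varphi$ is $O(\|\varphi\|_{C^k}(|\zeta|+\|\xi\|)^5)$ in these regions.
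\end{itemize}
The series defining $\mathcal T$ converges locally uniformly for small complex $\xi$. So $\mathsf R_\xi$ is analytic, and $\mathsf R_0=\mathsf R(\Psi_\tau)=1$. Moving the contours, and enlarging $k$ if necessary, we get
\begin{multline*}
\mathcal N=2\pi c_1\int\varphi\,dm_\Gamma\int_{\|\xi\|\le\eps_0}\mathsf R_\xi\,\hat\Phi(\zeta(\xi),\xi)\,e^{(\zeta(\xi)-1)T}d\xi\\+O\big(\|\Phi\|_{C^k}\|\varphi\|_{C^k}e^{-\eta_1T}\big).
\end{multline*}
We have $\mathsf R_\xi\hat\Phi(\zeta(\xi),\xi)=\int\Phi+O(\|\xi\|\|\Phi\|_{L^1})$. Rescaling $\xi$ by $\sqrt T$ and using \eqref{eq:pole}, we find $c>0$ such that
\begin{multline}\label{eq:smoothwindow}
\mathcal N=\frac{c}{T^{(\#\Theta-1)/2}}\Big(\int\Phi+O\big(T^{-1/2}\|\Phi\|_{L^1}\big)\Big)\int\varphi\,dm_\Gamma\\+O\big(\|\Phi\|_{C^k}\|\varphi\|_{C^k}e^{-\eta_1T}\big).
\end{multline}

By the proof of Theorem \ref{thm:hol}, after decreasing $\eta_1$, the same formula holds for
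\[\sum_C\ell(C)e^{-\ell(C)}\varphi(h_C)\Phi(\lambda(C)-T\sv).\]
We may assume that $T$ is large. For the function
\[\Phi_0(w)=\frac{T}{T+\psi(w)}\,e^{\psi(w)}1_B(w),\]
this sum equals $Te^{-T}$ times the sum in the theorem.

Smooth both $\Phi_0$ and $\varphi$ at scale $\delta=e^{-\eta_2T}$. Choose $\eta_2$ so small that the last term of \eqref{eq:smoothwindow} is $O(\delta\|\varphi\|_{\Lip})$ for the smoothed functions. The smoothing changes $\Phi_0$ by $O(\delta)$ outside the $\delta$-neighborhood of $\partial B$, which has volume $O(\delta)$. Applying \eqref{eq:smoothwindow} with $\varphi=1$ to a smooth majorant of this change shows that the total smoothing error is $O(\delta\|\varphi\|_{\Lip})$. Finally, $\int\Phi_0=(1+O(T^{-1}))\int_Be^\psi$ and $\int_Be^\psi\gg e^{-\eta T\#\Theta}$. The theorem follows on taking $\eta<\eta_2/(\#\Theta+1)$.
\end{proof}

\begin{thebibliography}{BCZZb}
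\footnotesize

\bibitem[Ben]{Ben} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires II}, Adv. Stud. Pure Math. 26 (2000).

\bibitem[BCZZa]{BCZZa} P.-L. Blayac, R. Canary, F. Zhu, A. Zimmer, \emph{Patterson--Sullivan theory for coarse cocycles}, preprint (2024).

\bibitem[BCZZb]{BCZZb} P.-L. Blayac, R. Canary, F. Zhu, A. Zimmer, \emph{Counting, mixing and equidistribution for GPS systems with applications to relatively Anosov groups}, arXiv:2404.09718.

\bibitem[Bow]{Bow} B. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).

\bibitem[CZZa]{CZZa} R. Canary, T. Zhang, A. Zimmer, \emph{Patterson--Sullivan measures for transverse subgroups}, arXiv:2304.11515.

\bibitem[CZZb]{CZZb} R. Canary, T. Zhang, A. Zimmer, \emph{Patterson--Sullivan measures for relatively Anosov groups}, arXiv:2308.04023.

\bibitem[CF]{CF} M. Chow, E. Fromm, \emph{Joint equidistribution of maximal flat cylinders and holonomies for Anosov homogeneous spaces}, arXiv:2305.03590.

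\bibitem[CO]{CO} M. Chow, H. Oh, \emph{Jordan and Cartan spectra in higher rank with applications to correlations}, arXiv:2308.16329.

\bibitem[CS22]{CS22} M. Chow, P. Sarkar, \emph{Exponential mixing of frame flows for convex cocompact locally symmetric spaces}, preprint (2022).

\bibitem[CS24]{CS24} M. Chow, P. Sarkar, \emph{Exponential prime orbit theorems for Anosov subgroups}, arXiv:2408.11274.

\bibitem[DOP]{DOP} F. Dal'bo, J.-P. Otal, M. Peign\'e, \emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. 118 (2000).

\bibitem[DMS]{DMS} B. Delarue, D. Monclair, A. Sanders, \emph{Locally homogeneous Axiom A flows I: projective Anosov subgroups and exponential mixing}, preprint (2024).

\bibitem[Dol98]{Dol98} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).

\bibitem[Dol02]{Dol02} D. Dolgopyat, \emph{On mixing properties of compact group extensions of hyperbolic systems}, Israel J. Math. 130 (2002).

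\bibitem[GLW]{GLW} Y. Guedes Bonthonneau, T. Lefeuvre, T. Weich, \emph{The spectrum of Anosov representations}, arXiv:2603.24519.

\bibitem[GR]{GR} Y. Guivarc'h, A. Raugi, \emph{Actions of large semigroups and random walks on isometric extensions of boundaries}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).

\bibitem[Hen]{Hen} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993).

\bibitem[KLP]{KLP} M. Kapovich, B. Leeb, J. Porti, \emph{Anosov subgroups: dynamical and geometric characterizations}, Eur. J. Math. 3 (2017).

\bibitem[KOP]{KOP} D. M. Kim, H. Oh, W. Pan, \emph{Higher-rank local mixing for cusped positive representations}, arXiv:2610.12254.

\bibitem[Kna]{Kna} A. Knapp, \emph{Lie groups beyond an introduction}, second edition, Birkh\"auser, 2002.

\bibitem[Lal]{Lal} S. Lalley, \emph{Distribution of periodic orbits of symbolic and Axiom A flows}, Adv. in Appl. Math. 8 (1987).

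\bibitem[LPS]{LPS} J. Li, W. Pan, P. Sarkar, \emph{Exponential mixing of frame flows for geometrically finite hyperbolic manifolds}, arXiv:2302.03798.

\bibitem[MMO]{MMO} G. Margulis, A. Mohammadi, H. Oh, \emph{Closed geodesics and holonomies for Kleinian manifolds}, Geom. Funct. Anal. 24 (2014).

\bibitem[MU]{MU} R. D. Mauldin, M. Urba\'nski, \emph{Graph directed Markov systems}, Cambridge University Press, 2003.

\bibitem[PS]{PS} M. Pollicott, R. Sharp, \emph{Exponential error terms for growth functions on negatively curved surfaces}, Amer. J. Math. 120 (1998).

\bibitem[Qui]{Qui} J.-F. Quint, \emph{Mesures de Patterson--Sullivan en rang sup\'erieur}, Geom. Funct. Anal. 12 (2002).

\bibitem[RL]{RL} J. Rivera-Letelier, \emph{A connecting lemma for rational maps satisfying a no-growth condition}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem[Rue]{Rue} D. Ruelle, \emph{An extension of the theory of Fredholm determinants}, Publ. Math. IH\'ES 72 (1990).

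\bibitem[SW]{SW} P. Sarkar, D. Winter, \emph{Exponential mixing of frame flows for convex cocompact hyperbolic manifolds}, Compos. Math. 157 (2021).

\bibitem[ST]{ST} B. Schapira, S. Tapie, \emph{Regularity of entropy, geodesic currents and entropy at infinity}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem[Wen]{Wen} R. Wen, \emph{Finiteness of Bowen--Margulis--Sullivan measure for Gromov--Patterson--Sullivan systems}, arXiv:2604.03982.

\bibitem[Wu]{Wu} W. Wu, \emph{Exponential mixing of frame flows in negative curvature}, arXiv:2612.32366.

\bibitem[Yam]{Yam} A. Yaman, \emph{A topological characterisation of relatively hyperbolic groups}, J. Reine Angew. Math. 566 (2004).

\bibitem[Yan]{Yan} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019).

\end{thebibliography}

\end{document}
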